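\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{{\mathcal L}^+_{G,S}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\pt}[1]{\vskip 3mm\noindent{\bf #1}}

\title{A GAUSS--BONNET FORMULA AND SYSTOLES\\ IN HIGHER TEICHM\"ULLER THEORY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let $G$ be a split real simple group of adjoint type and $S$ a closed oriented
surface of genus at least two. For each simple root of $G$, a positive
(equivalently, Hitchin) representation of $\pi_1(S)$ determines a length function
and a geodesic current. We prove that a weighted sum of the lengths of these
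currents does not depend on the representation: it is an explicit multiple of
$\chi(S)$. It is the minimum of a symmetric pairing on the higher Teichm\"uller
space, attained exactly on the diagonal. We deduce a systolic inequality: for each
simple root, every positive representation has a closed geodesic of root length at
most $C_G\sqrt{|\chi(S)|}$. For $PGL_3$ there is no uniform bound if the geodesic
is required to be simple.
\end{abstract}

\section{Introduction}

{\bf Summary}. Much of the geometry of the classical Teichm\"uller space rests on
three facts. The area of a hyperbolic surface is a topological invariant. The
Liouville currents lie on a hyperboloid for a symmetric intersection form. Every
hyperbolic surface carries a closed geodesic whose length is bounded in terms of
the genus.

Fock and Goncharov \cite{FG} described the Hitchin components \cite{H} of all split
groups as spaces of positive representations, and proposed to build a
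Teichm\"uller--Thurston theory for them. With the obvious notion of length the
third fact already fails for $PGL_3$: all translation lengths in the symmetric
space can tend to infinity at once.

We prove versions of all three facts for every split simple group. The point is to
use two dual bases together. Currents are attached to the fundamental weights, and
lengths are measured by the simple roots.

\pt{1. Lengths and currents}.
Throughout, $S$ is a closed oriented surface with $\chi(S)<0$, $\Gamma=\pi_1(S)$,
and $G$ is a split real simple group of adjoint type and rank $r$. Let $\mathfrak a$
be its Cartan subspace, $\alpha_i$ the simple roots and $\omega_i$ the fundamental
weights. We normalise the invariant scalar product so that long roots have square
length $2$, and define $d_i$, $a_{ij}$ and $h\in\mathfrak a$ by
\[
d_i=\frac{2}{(\alpha_i,\alpha_i)},\qquad
\alpha_i=\sum_j a_{ij}\,\omega_j,\qquad \alpha_1(h)=\dots=\alpha_r(h)=1 .
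\]
The matrix $d_ia_{ij}=(\alpha_i^\vee,\alpha_j^\vee)$ is symmetric, and
$|h|^2=\sum d_i\,\omega_i(h)$. For $PGL_m$ one has $d_i=1$ and $|h|^2=(m^3-m)/12$.

Let $\LL$ be the moduli space of positive representations $\rho:\Gamma\to G(\R)$.
For $\gamma\ne1$ the element $\rho(\gamma)$ is conjugate to
$\exp\lambda_\rho(\gamma)$, with $\lambda_\rho(\gamma)$ in the open Weyl chamber. We
call $\alpha_i(\lambda_\rho(\gamma))$ the {\it $\alpha_i$-length} of $\gamma$. For
$PGL_m$ it is the logarithm of the ratio of the $i$-th and $(i+1)$-st eigenvalues.
It depends on the orientation of $\gamma$.

Let $S^1$ be the boundary at infinity of $\Gamma$. A {\it current} is a
$\Gamma$-invariant Radon measure on the space
${\mathcal G}=\{(x,y)\in S^1\times S^1: x\ne y\}$ of oriented geodesics. The function
$\lambda_\rho$ has a unique continuous linear extension from closed geodesics to
currents.

The representation $\rho$ has a limit curve in the flag variety. Its cross-ratio in
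the $i$-th fundamental representation defines a current $\nu_i^\rho$ (Section 2.3).
Currents of this kind were introduced by Labourie \cite{La2} and Martone--Zhang
\cite{MZ}.

\pt{2. The Gauss--Bonnet formula}.

\begin{definition}
The $i$-th {\em root volume} of $\rho\in\LL$ is
$V_i(\rho):=\alpha_i(\lambda_\rho(\nu_i^\rho))$.
\end{definition}

Root volumes are positive numbers.

\begin{theorem}\label{GB}
For every $\rho\in\LL$,
\begin{equation}\label{eqGB}
\sum_{i=1}^r d_i\,V_i(\rho)=4\pi^2\,|h|^2\,|\chi(S)| .
\end{equation}
\end{theorem}

{\bf Examples}. 1. For $PGL_2$ the number $V_1$ is $\pi$ times the hyperbolic area,
so (\ref{eqGB}) is the usual Gauss--Bonnet formula.

2. For $PGL_3$, reversing geodesics gives $V_1=V_2$. Hence $V_1=4\pi^2|\chi(S)|$ for
every convex projective structure on $S$.

\vskip 2mm
The Liouville volume of Bridgeman, Canary, Labourie and Sambarino \cite{BCLS2} is a
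different quantity. Up to normalisation it is the length of $\nu_1^\rho$ measured by
the highest root, and it is not constant.

\pt{3. A pairing on the higher Teichm\"uller space}.

\begin{definition}
For $\rho,\sigma\in\LL$ set
$\langle\rho,\sigma\rangle:=\sum_i d_i\,\alpha_i(\lambda_\sigma(\nu_i^\rho))$.
\end{definition}

The pairing is invariant under the diagonal action of the mapping class group.

\begin{theorem}\label{pairing}
One has $\langle\rho,\sigma\rangle=\langle\sigma,\rho\rangle$ and
\[
\langle\rho,\sigma\rangle\ \ge\ 4\pi^2\,|h|^2\,|\chi(S)| ,
\]
with equality if and only if $\rho=\sigma$ in $\LL$.
\end{theorem}

For $PGL_2$ this is the hyperboloid model of Bonahon, together with Thurston's
inequality for the length of a random geodesic \cite{Bon}.

For $PGL_m$, Potrie and Sambarino \cite{PS} proved that each simple root length has
entropy one; see \cite{Sa} for other groups. In \cite{BCLS2} the current
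$\nu_1^\rho$ is identified with the measure of maximal entropy for $\alpha_1$. Thus
the function $\sigma\mapsto\alpha_1(\lambda_\sigma(\nu_1^\rho))$ was known to be
minimal at $\rho$. Proposition \ref{ineq} extends this to all roots and groups, with
a direct proof. The new input is a reciprocity law (Theorem \ref{recip}). It makes
the weighted sum symmetric, and this forces the value of its minimum to be
constant.

\pt{4. Systoles}.

\begin{definition}
The $i$-th {\em systole} of $\rho$ is
$\sys_i(\rho):=\inf_{\gamma\ne1}\alpha_i(\lambda_\rho(\gamma))$.
\end{definition}

\begin{theorem}\label{systole}
Let $\rho\in\LL$ and $1\le i\le r$.

a) Every simple closed geodesic on $S$ either has $\alpha_i$-length at most
$\sqrt{8V_i(\rho)}$, or is crossed by a closed geodesic which does.

b) Consequently
\[
\sum_{i=1}^r d_i\,\sys_i(\rho)^2\ \le\ 32\pi^2\,|h|^2\,|\chi(S)| .
\]
\end{theorem}

So the bound holds on the entire Hitchin component, however $\rho$ degenerates.
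The collar lemmas for root lengths, such as \cite{BP}, give bounds in the opposite
direction. See the survey \cite{C} for the role of root lengths in the search for
higher analogues of the geometry of the moduli space.

On a hyperbolic surface a shortest geodesic is simple, and there is even a pants
decomposition of bounded length \cite{Be}. This does not survive in higher rank.

\begin{theorem}\label{simple}
Let $G=PGL_3$. For every $S$ and every $L>0$ there is $\rho\in\LL$ for which all
simple closed geodesics have $\alpha_1$-length and $\alpha_2$-length greater than $L$.
\end{theorem}

\pt{5. Coda}.
Let us say what is left open. For $PGL_2$ the systole is $O(\log|\chi(S)|)$. We do
not know whether the square root in Theorem \ref{systole} is the true order of growth
in higher rank.

The reciprocity law holds for two different groups. If $\rho$ takes values in $G$
and $\sigma$ in the adjoint form of the Langlands dual group, with simple roots
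$\alpha_i^\vee$, it gives
\[
\sum_i\alpha_i^\vee(\lambda_\sigma(\nu_i^\rho))=\sum_i\alpha_i(\lambda_\rho(\nu_i^\sigma)).
\]
Section 1.17 of \cite{FG} asks for a duality between the two moduli spaces
themselves, with the canonical pairing as its tropical limit. We do not claim that
our pairing has this limit in higher rank.

\section{Positive curves and their currents}

\pt{1. Background}.
Fix a hyperbolic metric on $S$, with length function $\ell$. Let $M$ be the unit
tangent bundle of $S$, $\widetilde M={\mathcal G}\times\R$ that of the universal cover,
and $X$ the geodesic vector field. The geodesic $(x,y)$ runs from $x$ to $y$. A
current $\mu$ gives a finite flow-invariant measure $\widehat\mu=\mu\otimes ds$ on
$M$. The attracting and repelling points of $\gamma$ are $\gamma^+$ and $\gamma^-$.

Fix a pinning of $G$, with Borel subgroups $B^\pm=HU^\pm$ and Chevalley generators
$e_j,f_j$. Lusztig's semigroup $U^-_{>0}$ \cite{Lu} consists of the products
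\begin{equation}\label{lus}
\exp(t_1f_{j_1})\cdots\exp(t_Nf_{j_N}),\qquad t_k>0,
\end{equation}
along a reduced word for $w_0$. It is connected, lies in $B^+w_0B^+$, and contains
$\exp(t\sum f_j)$ for $t>0$. We use the following known facts.

\vskip 2mm
(P1) \cite[Theorems 1.13--1.15 and Section 7]{FG}. The space $\LL$ is the Hitchin
component. It is a connected real analytic manifold containing the Fuchsian
representations. Each $\rho\in\LL$ has a continuous equivariant positive map
$\xi=\xi_\rho$ from $S^1$ to the real flag variety, and $\xi(\gamma^+)$ is the
attracting flag of $\rho(\gamma)$. A positive triple of flags has trivial stabiliser.

(P2) \cite[Section 7.3]{FG}. Choose a point $\infty\in S^1$ and order its complement
by the orientation. After conjugating $\rho$ in $G(\R)$,
\[
\xi(\infty)=B^-,\qquad \xi(x)=n(x)\cdot B^+,\qquad n(x)\in U^-,\qquad
n(x)^{-1}n(x')\in U^-_{>0}\ \text{ for } x<x' .
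\]
(One normalisation serves all finite configurations on the curve, since a single
triple determines it up to $H(\R_{>0})$.) We call this a {\it chart}.

(P3) Positive representations are Anosov for the Borel subgroup \cite{La1,GW}. Hence,
by \cite[Section 6]{BCLS1}, near every point of $\LL$ there are real analytic maps
$\sigma\mapsto \Phi_{i,\sigma}$ to a Banach space of H\"older functions on $M$, such
that the integral of $\Phi_{i,\sigma}$ over a closed geodesic $\gamma$ is
$\omega_i(\lambda_\sigma(\gamma))$.

\vskip 2mm
Let $E_i$ be the fundamental module of highest weight $\omega_i$, with a fixed
Euclidean norm. Elements of $G(\R)$ act on it by real linear maps of determinant
$\pm1$, defined up to sign. The sign will never matter. Let $v_i$ be a highest
vector and $\varphi_i\in E_i^*$ the coordinate on the lowest weight line, with
$\varphi_i(\overline w_0v_i)=1$. The group $B^+$ preserves the lines $\R v_i$ and
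$\R\varphi_i$ and the plane $\R v_i+\R f_iv_i$. So the flag $\xi(y)$ determines two
lines and a plane, which we write as $\R v_i(y)$, $\R\varphi_i(y)$ and
$\R v_i(y)+\R w_i(y)$.

\pt{2. Lengths of currents}.
Let $c:\Gamma\times S^1\to\R$ be a continuous cocycle:
$c(\gamma\delta,y)=c(\gamma,\delta y)+c(\delta,y)$. Choose a smooth compactly
supported function $\eta$ on $\widetilde M$ with $\sum_\gamma\eta\circ\gamma=1$. For
$p=(x,y,s)$ put
\begin{equation}\label{Psi}
\Psi(p)=-\sum_{\delta\in\Gamma}\eta(\delta p)\,c(\delta,y),\qquad\text{so that}\qquad
\Psi(\gamma p)=\Psi(p)+c(\gamma,y).
\end{equation}
Then $X\Psi$ is a continuous function on $M$. Its integral over the closed geodesic
$\gamma$ is the period $c(\gamma,\gamma^+)$. Set $c(\mu)=\int_MX\Psi\,d\widehat\mu$.
Multiples of closed geodesics are dense among currents \cite{Si}, so $c(\mu)$ depends
only on the periods.

Taking $v_i(y),w_i(y)$ orthonormal, consider the cocycles
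\begin{equation}\label{cocycles}
c_i(\gamma,y)=\log\|\rho(\gamma)v_i(y)\|,\qquad
\beta_i(\gamma,y)=\log\frac{\|\rho(\gamma)v_i(y)\|^2}{\|\rho(\gamma)(v_i(y)\wedge w_i(y))\|}.
\end{equation}
Their periods are $\omega_i(\lambda_\rho(\gamma))$ and $\alpha_i(\lambda_\rho(\gamma))$.
This constructs the extension of $\lambda_\rho$ to currents:
\[
\omega_i(\lambda_\rho(\mu))=c_i(\mu),\qquad \alpha_i(\lambda_\rho(\mu))=\beta_i(\mu).
\]

\pt{3. The Toda equations}.
Work in a chart. Let $u_1(x),\dots,u_r(x)$ be the coordinates of $n(x)$ in
$U^-/[U^-,U^-]=\bigoplus\R f_j$. They are continuous and strictly increasing.

\begin{lemma}\label{rect}
The curve $\xi$ is rectifiable. For any parameter on $S^1$ in which $\xi$ is
Lipschitz, one has almost everywhere
\begin{equation}\label{ode}
n'=n\sum_j u_j'\,f_j .
\end{equation}
\end{lemma}

{\bf Proof}. Write $n(x)^{-1}n(x')$ as a product (\ref{lus}). The sum of the $t_k$
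with $j_k=j$ is $\Delta u_j=u_j(x')-u_j(x)$. All $t_k$ are positive. So in any linear
representation, for $x'$ close to $x$,
\[
n(x)^{-1}n(x')=1+\sum_j\Delta u_j\,f_j+O\Big(\big(\textstyle\sum_j\Delta u_j\big)^2\Big).
\]
Both claims follow, since two charts cover $S^1$. \qed

\vskip 2mm
The flags $\xi(x)$ and $\xi(y)$ are opposite for $x\ne y$, so we may define
\[
F_i(x,y)=\log|\varphi_i(x)(v_i(y))| .
\]
Rescaling the vectors adds to $F_i$ a function of $x$ and a function of $y$. In a
chart we take $v_i(y)=n(y)v_i$, $w_i(y)=n(y)f_iv_i$ and
$\varphi_i(x)=\varphi_i\circ n(x)^{-1}$. Define $i^*$ by
$\omega_{i^*}=-w_0\omega_i$.

\begin{proposition}\label{toda}
In a chart, with a parameter as in Lemma \ref{rect},
\begin{align}
\partial_x\partial_yF_i&=u_{i^*}'(x)\,u_i'(y)\,\exp\Big(-\sum_ja_{ij}F_j(x,y)\Big),\label{T1}\\
\partial_x\,\frac{\varphi_i(x)(w_i(y))}{\varphi_i(x)(v_i(y))}
&=u_{i^*}'(x)\,\exp\Big(-\sum_ja_{ij}F_j(x,y)\Big).\label{T2}
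\end{align}
The first identity holds in the sense of distributions off the diagonal. The second
holds for every $y$ and almost every $x\neq y$.
\end{proposition}

For smooth curves, (\ref{T1}) is the classical solution of the Toda system \cite{LS}.
The algebraic identity behind it is a case of \cite[Theorem 1.17]{FZ}.

\vskip 2mm
{\bf Proof}. We have $f_jv_i=0$ for $j\ne i$ and $\varphi_i\circ f_j=0$ for
$j\ne i^*$. Put $g=n(x)^{-1}n(y)$. By (\ref{ode}) and the chain rule, the left hand
sides equal $u_{i^*}'(x)u_i'(y)R(g)$ and $u_{i^*}'(x)R(g)$, where
\[
R(g)=\frac{\varphi_i(f_{i^*}gv_i)\,\varphi_i(gf_iv_i)-\varphi_i(gv_i)\,\varphi_i(f_{i^*}gf_iv_i)}
{\varphi_i(gv_i)^2}.
\]
The vectors $v_i\wedge f_iv_i$ and $\varphi_i\wedge(\varphi_i\circ f_{i^*})$ are
$U^+$-invariant. So $R$ is invariant under $U^+$ on both sides, as are the functions
$\varphi_j(gv_j)$. For $g=\overline w_0t$ with $t\in H$, the weight of
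$v_i\wedge f_iv_i$ being $2\omega_i-\alpha_i$, we find $|R(g)|=|t^{-\alpha_i}|$ and
$|\varphi_j(gv_j)|=|t^{\omega_j}|$. Hence on the open Bruhat cell
\[
|R(g)|=\prod_j|\varphi_j(gv_j)|^{-a_{ij}} .
\]
The sign of $R$ is therefore constant on $U^-_{>0}$, and also on $(U^-_{>0})^{-1}$.
To find it, take $n(x)=\exp(x\sum f_j)$. Then
\begin{equation}\label{fuchs}
F_i=2\omega_i(h)\log|x-y|+{\rm const},\qquad R=\frac{2\omega_i(h)}{(x-y)^2}>0 .
\end{equation}
This proves both formulas. \qed

\vskip 2mm
A {\it box} is a product of two arcs of $S^1$ with disjoint closures. By (\ref{T1})
there is a positive measure $\nu_i=\nu_i^\rho=\partial_x\partial_yF_i\,dx\,dy$ on
$\mathcal G$, with
\begin{equation}\label{box}
\nu_i([x,x']\times[y,y'])=F_i(x,y)+F_i(x',y')-F_i(x,y')-F_i(x',y).
\end{equation}
The right hand side does not depend on the choice of vectors. So $\nu_i$ is
independent of the chart and $\Gamma$-invariant.

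Let $\gamma\ne1$, let $I$ and $I'$ be the two open arcs with endpoints $\gamma^\pm$,
and let $J_0$ be a fundamental arc for $\gamma$ in $I'$. The covectors
$\varphi_i(\gamma^\pm)$ are eigenvectors for the two extreme eigenvalues of
$\rho(\gamma)$. So (\ref{box}) gives
\begin{equation}\label{period}
\nu_i(I\times J_0)=\omega_i\big(\lambda_\rho(\gamma)+\lambda_\rho(\gamma^{-1})\big).
\end{equation}

By (\ref{T1}), $\nu_i$ has full support and is equivalent to a product of two
non-atomic measures. Hopf's argument then shows that $\widehat\nu_i$ is ergodic.

\pt{4. Conditional measures}.
For $y\in S^1$ the function $x\mapsto\varphi_i(x)(w_i(y))/\varphi_i(x)(v_i(y))$ on
$S^1-\{y\}$ is well defined up to an affine change. It is strictly monotone by
(\ref{T2}). Take $v_i(y),w_i(y)$ orthonormal, and let $|\cdot|_y=|\cdot|^\rho_{i,y}$
be the pull-back of Lebesgue measure by this function.

\begin{lemma}\label{cond}
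a) The conditional measure of $\nu_i$ on $\{(x,y):x\neq y\}$, for fixed $y$, is
proportional to $|\cdot|_y$.

b) One has $|\gamma A|_{\gamma y}=e^{\beta_i(\gamma,y)}|A|_y$. In particular
$\gamma$ multiplies $|\cdot|_{\gamma^+}$ by $e^{\alpha_i(\lambda_\rho(\gamma))}$.

c) The density of $|\cdot|_{y'}$ with respect to $|\cdot|_y$ is continuous and
positive on $S^1-\{y,y'\}$. If $B=I\times J$ is a box and $y,y'\in J$, the
oscillation of its logarithm on $I$ is at most
\[
\max\big(2\nu_i(B),\,\nu_i^-(B)\big),\qquad\text{where }\ \nu_i^-:=\sum_{j\ne i}|a_{ij}|\,\nu_j .
\]

d) In a chart with $\infty=y$, the measure $|\cdot|_y$ is proportional to $du_{i^*}$.
\end{lemma}

{\bf Proof}. Part a) is the comparison of (\ref{T1}) with (\ref{T2}).

For b), write $\rho(\gamma)v_i(y)=av_i(\gamma y)$ and
$\rho(\gamma)w_i(y)\equiv bw_i(\gamma y)$ modulo $v_i(\gamma y)$. The affine
coordinate is multiplied by $a/b$, and $|a/b|=e^{\beta_i(\gamma,y)}$.

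For c), by (\ref{T2}) the logarithm of the density is
$\sum_ja_{ij}(F_j(x,y)-F_j(x,y'))$ plus a constant. By (\ref{box}) its increment
between two points of $I$ is $\pm(2\nu_i-\nu_i^-)(B')$ for a box $B'\subset B$.

For d), we may take $v_i(\infty)=\overline w_0v_i$ and
$w_i(\infty)=e_{i^*}\overline w_0v_i$. The affine coordinate is then $-u_{i^*}(x)$. \qed

\section{The reciprocity law}

In this section $\rho$ and $\sigma$ are positive representations of $\Gamma$ to two
groups $G$ and $G'$, possibly different.

\begin{theorem}\label{recip}
For fundamental weights $\omega_i$ of $G$ and $\omega_j'$ of $G'$,
\[
\omega_j'(\lambda_\sigma(\nu_i^\rho))=\omega_i(\lambda_\rho(\nu_j^\sigma)).
\]
\end{theorem}

The proof identifies both sides with the helicity integral $\int_M\theta\wedge d\theta'$,
as in Arnold's work on asymptotic linking numbers \cite{A}. The required $1$-forms are
singular for the smooth structure of $M$, so we first change coordinates.

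\vskip 2mm
{\bf Proof}. By Lemma \ref{rect}, the curve $x\mapsto(x,\xi_\rho(x),\xi_\sigma(x))$ in
the product of the visual circle and the two flag varieties is rectifiable.
Parametrise $S^1$ by its arclength. Then the visual angle, $\xi_\rho$ and $\xi_\sigma$
are Lipschitz. The group $\Gamma$ acts on the ambient compact manifold by
diffeomorphisms preserving the curve, so it acts on $S^1$ by bi-Lipschitz maps.

Use this parameter for $x$ and $y$, and let $s$ be the signed distance from the
point of the geodesic nearest to a fixed origin. In the coordinates $(x,y,s)$ the
group $\Gamma$ acts on $\widetilde M$ by orientation preserving, locally bi-Lipschitz
maps. The function $\eta$ is Lipschitz.

Let $F=F_i$ be defined by unit vectors, let $c=c_i$ be the cocycle (\ref{cocycles}),
and let $\Psi$ be given by (\ref{Psi}). These functions are locally Lipschitz, and
\[
F(\gamma x,\gamma y)=F(x,y)-c(\gamma,y)+(\text{a function of }\gamma\text{ and }x).
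\]
Together with (\ref{Psi}), this shows that the $1$-form
\[
\theta=\partial_yF\,dy+d\Psi
\]
is $\Gamma$-invariant. Its coefficients are locally bounded. By (\ref{T1}), so are
those of its distributional differential $d\theta=\partial_x\partial_yF\,dx\wedge dy$.
Define $\Psi'$ and $\theta'$ in the same way from $\sigma$ and $\omega_j'$. Then
\[
\int_{\widetilde M}\eta\,d\theta\wedge\theta'=\int_MX\Psi'\,d\widehat\nu_i^\rho
=\omega_j'(\lambda_\sigma(\nu_i^\rho)),\qquad
\int_{\widetilde M}\eta\,\theta\wedge d\theta'=\omega_i(\lambda_\rho(\nu_j^\sigma)).
\]
By mollification, the Leibniz rule holds for locally bounded forms with locally
bounded differentials. So the difference of the two integrals is
$-\int d\eta\wedge\theta\wedge\theta'$. Since $\theta\wedge\theta'$ is invariant,
\[
\int d\eta\wedge\theta\wedge\theta'
=\sum_\gamma\int(\eta\circ\gamma)\,d\eta\wedge\theta\wedge\theta'
=\int\eta\;d\Big(\sum_\gamma\eta\circ\gamma^{-1}\Big)\wedge\theta\wedge\theta'=0 .
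\]
This proves the theorem. \qed

\vskip 2mm
For $G'=G$ we have
$\langle\rho,\sigma\rangle=\sum_{i,j}d_ia_{ij}\,\omega_j(\lambda_\sigma(\nu_i^\rho))$.
The matrix $d_ia_{ij}$ is symmetric, so
\begin{equation}\label{sym}
\langle\rho,\sigma\rangle=\langle\sigma,\rho\rangle .
\end{equation}
For Langlands dual groups the two Cartan matrices are transposed, which gives the
identity of Section 1.5.

\section{Return maps and the Gauss--Bonnet formula}

\pt{1. A cross-section}.
Let $\zeta\in\Gamma$ represent a simple closed geodesic. Its axis $Z$ cuts $S^1$ into
open arcs $I$ and $I'$. Let $J\subset I'$ be a compact arc contained in a fundamental
arc for $\zeta$, and set $B=I\times J$. Fix $\rho$ and $i$, and put $\mu=\nu_i^\rho$.

To $(x,y)\in B$ assign the unit tangent vector $p(x,y)$ of this geodesic at its
crossing with $Z$. Distinct translates of $Z$ are disjoint. So, up to a null set, $p$
embeds $B$ in $M$ as a cross-section of the geodesic flow. Since $\widehat\mu$ is
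ergodic and $\mu(B)>0$, the flow is a suspension over the first return map $T$ of
$(B,\mu)$. This map is invertible, measure preserving and ergodic.

Explicitly, $T(x,y)=(\gamma^{-1}x,\gamma^{-1}y)$. Here $\gamma=\gamma(x,y)$ is such
that $(x,y)\in\gamma B$, and $\gamma Z$ is the first translate with this property
crossed after $Z$. The axes $Z$ and $\gamma Z$ are disjoint and have no common
endpoint, so
\begin{equation}\label{nest}
\overline I\subset\gamma I .
\end{equation}
For $\sigma\in\LL$ define
\[
\tau_\sigma(x,y)=\log\frac{|\gamma I|^\sigma_{i,y}}{|I|^\sigma_{i,y}}>0 .
\]

\begin{lemma}\label{kac}
$\displaystyle\int_B\tau_\sigma\,d\mu=\alpha_i(\lambda_\sigma(\mu))$.
\end{lemma}

{\bf Proof}. Let $\beta$ be the cocycle $\beta_i$ of $\sigma$, and $\Psi$ the
corresponding function (\ref{Psi}). Let $\Theta(x,y)$ be the integral of $X\Psi$ from
$p(x,y)$ to its first return. Then $\Theta$ is integrable and
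$\int_B\Theta\,d\mu=\beta(\mu)$. By (\ref{Psi}) and Lemma \ref{cond}b),
\begin{align*}
\Theta(x,y)&=\beta(\gamma,\gamma^{-1}y)+\Psi(p(T(x,y)))-\Psi(p(x,y)),\\
\tau_\sigma(x,y)&=\beta(\gamma,\gamma^{-1}y)+\log|I|^\sigma_{i,\gamma^{-1}y}-\log|I|^\sigma_{i,y}.
\end{align*}
So $\tau_\sigma=\Theta+k\circ T-k$ for a finite measurable function $k$. Birkhoff's
theorem applies to $\Theta$ and to the positive function $\tau_\sigma$. Almost every
orbit returns infinitely often to a set on which $k$ is bounded. Hence the two
ergodic averages have the same limit. \qed

\vskip 2mm
In particular $V_i(\rho)>0$.

\pt{2. The inequality}.

\begin{proposition}\label{ineq}
For $\rho,\sigma\in\LL$ and every $i$ one has
$\alpha_i(\lambda_\sigma(\nu_i^\rho))\ge V_i(\rho)$. If equality holds for all $i$,
then $\rho$ and $\sigma$ are conjugate.
\end{proposition}

{\bf Proof}. Fix $y\in J$, and consider the arcs $\delta I\subsetneq I$ with
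$\delta\in\Gamma$ and $y\in\delta J$. Call them {\it $y$-arcs}. Any two are nested or
disjoint, and each lies in finitely many others. Let $I_1(y),I_2(y),\dots$ be the
maximal ones, and put
\[
p_k^\sigma(y)=|I_k(y)|^\sigma_{i,y}\,/\,|I|^\sigma_{i,y}.
\]
The earlier passages of the geodesic $(x,y)$ through the cross-section correspond to
the $y$-arcs containing $x$. The most recent one corresponds to the maximal arc.
Ratios of measures are preserved by $\Gamma$, by Lemma \ref{cond}b). Therefore
\[
\tau_\sigma(T^{-1}(x,y))=-\log p_k^\sigma(y)\qquad\text{for }x\in I_k(y).
\]
Let $\overline\mu$ be the projection of $\mu|_B$ to $J$. By Lemmas \ref{cond}a) and
\ref{kac},
\[
\alpha_i(\lambda_\sigma(\mu))-V_i(\rho)
=\int_J\ \sum_kp_k^\rho(y)\log\frac{p_k^\rho(y)}{p_k^\sigma(y)}\ d\overline\mu(y).
\]
The arcs $I_k(y)$ are disjoint, so $\sum_kp_k^\sigma(y)\le1$. The map $T^{-1}$ is
defined almost everywhere, so $\sum_kp_k^\rho(y)=1$ for almost every $y$. By Jensen's
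inequality the integrand is non-negative. It vanishes only if
$p^\rho_k(y)=p_k^\sigma(y)$ for all $k$.

Suppose that equality holds. Then $\tau_\rho=\tau_\sigma$ almost everywhere. Summing
along backward orbits we find that, for almost every $y$, the normalised restrictions
of $|\cdot|^\rho_{i,y}$ and $|\cdot|^\sigma_{i,y}$ to $I$ agree on all $y$-arcs. For each
$N$ the $y$-arcs of depth $N$ have full mass for the first measure, hence for the
second. Their diameters tend to zero as $N\to\infty$, and the measures have no atoms.
So the two normalised measures coincide. They depend continuously on $y$, and
$\overline\mu$ has full support. Thus they coincide for every $y\in J$.

If this holds for all $i$, take charts for $\rho$ and $\sigma$ with $\infty=y\in J$.
By Lemma \ref{cond}d), $du_j^\rho=\kappa_j\,du_j^\sigma$ on $I$ for constants
$\kappa_j>0$. Conjugating $\sigma$ by $H(\R_{>0})$ we make $\kappa_j=1$. By uniqueness
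for the linear equation (\ref{ode}), a further conjugation by $U^-$ gives
$\xi_\rho=\xi_\sigma$ on $I$. Positive triples have trivial stabilisers, so
$\rho(\gamma)=\sigma(\gamma)$ whenever $\gamma I\cap I\ne\emptyset$. These elements
generate $\Gamma$, because the translates of $I$ form an open cover of the connected
space $S^1$. \qed

\pt{3. Proof of Theorems \ref{GB} and \ref{pairing}}.
Let $\sigma_0$ be the Fuchsian representation of our hyperbolic metric, so that
$\lambda_{\sigma_0}=\ell\cdot h$. Then
\[
\sum_id_i\,\widehat\nu_i^\rho(M)=\langle\rho,\sigma_0\rangle=\langle\sigma_0,\rho\rangle .
\]
The right hand side is continuous in $\rho$ by (P3). So the masses of the measures
$\widehat\nu_i^\rho$ are locally bounded on $\LL$.

Restrict $\rho$ and $\sigma$ to a small coordinate ball. By (P3), the functions
$\sigma\mapsto\langle\rho,\sigma\rangle$ have second derivatives bounded uniformly in
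$\rho$. By Proposition \ref{ineq}, such a function is minimal at $\sigma=\rho$. Using
(\ref{sym}) for the second estimate, we get
\[
0\le\langle\rho,\sigma\rangle-\langle\rho,\rho\rangle\le C|\rho-\sigma|^2,\qquad
0\le\langle\rho,\sigma\rangle-\langle\sigma,\sigma\rangle\le C|\rho-\sigma|^2 .
\]
Thus $|\langle\rho,\rho\rangle-\langle\sigma,\sigma\rangle|\le C|\rho-\sigma|^2$. The
function $\langle\rho,\rho\rangle=\sum d_iV_i(\rho)$ has zero derivative, and $\LL$ is
connected. So it is constant.

We compute it at $\sigma_0$. By (\ref{fuchs}),
$\nu_i^{\sigma_0}=2\omega_i(h)\,dx\,dy/(x-y)^2$. The measure $dx\,dy\,ds/(x-y)^2$ is
one half of the standard volume of $M$, so its total mass is $2\pi^2|\chi(S)|$. Hence
\[
\langle\sigma_0,\sigma_0\rangle=4\pi^2|\chi(S)|\sum_id_i\,\omega_i(h)=4\pi^2|h|^2|\chi(S)| .
\]
This is Theorem \ref{GB}. Theorem \ref{pairing} follows from it, (\ref{sym}) and
Proposition \ref{ineq}. \qed

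\section{Short geodesics}

\pt{1. Closing a return}. We keep the notation of Section 4.1, and write
$|\cdot|_y=|\cdot|^\rho_{i,y}$.

\begin{lemma}\label{closing}
Let $(x,y)\in B$ have first return element $\gamma$. Then the axis of $\gamma$ crosses
$Z$, and
\[
\alpha_i(\lambda_\rho(\gamma))\le\tau_\rho(x,y)+\max\big(2\nu_i(B),\nu_i^-(B)\big).
\]
\end{lemma}

{\bf Proof}. By (\ref{nest}), $\gamma^{-1}\overline I\subset I$ and
$\gamma\overline{I'}\subset I'$. So $\gamma^-\in I$ and $\gamma^+\in I'$, which is the
first claim.

Both $y$ and $y'=\gamma^{-1}y$ lie in $J$. Let $\psi$ be the density of
$|\cdot|_{y'}$ with respect to $|\cdot|_y$. By Lemma \ref{cond}b) there is a constant
$\kappa$ such that $|\gamma^{-1}A|_{y'}=\kappa|A|_y$ for all $A$. Taking $A=\gamma I$
gives
\[
\tau_\rho(x,y)=\log(\overline\psi/\kappa),\qquad\text{where }\ \overline\psi=|I|_{y'}/|I|_y
\]
is the mean value of $\psi$ on $I$.

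Now let $A$ be an arc shrinking to $\gamma^-$. The measures $|\cdot|_y$ and
$|\cdot|_{\gamma^+}$ have continuous positive relative density near $\gamma^-$. So, by
Lemma \ref{cond}b), the ratio $|\gamma^{-1}A|_y/|A|_y$ tends to
$e^{-\alpha_i(\lambda_\rho(\gamma))}$. It also tends to $\kappa/\psi(\gamma^-)$. Therefore
\[
\alpha_i(\lambda_\rho(\gamma))-\tau_\rho(x,y)=\log\big(\psi(\gamma^-)/\overline\psi\big).
\]
Since $\gamma^-\in I$, Lemma \ref{cond}c) bounds the right hand side. \qed

\pt{2. Choosing the box}.

\begin{proposition}\label{cross}
Let $\zeta$ be a simple closed geodesic and $a=\lambda_\rho(\zeta)+\lambda_\rho(\zeta^{-1})$.
For every $b$ with $0<b\le\omega_i(a)$ there is a closed geodesic $\gamma$ crossing
$\zeta$ such that
\[
\alpha_i(\lambda_\rho(\gamma))\le\frac{V_i(\rho)}{b}+2b .
\]
\end{proposition}

{\bf Proof}. The measures $\nu_i(I\times\cdot\,)$ and $\nu_i^-(I\times\cdot\,)$ descend
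to the circle $I'/\langle\zeta\rangle$. By (\ref{period}), the first has total mass
$\omega_i(a)$. The second has total mass
\begin{equation}\label{mass}
\sum_{j\ne i}|a_{ij}|\,\omega_j(a)=2\omega_i(a)-\alpha_i(a)\le2\omega_i(a).
\end{equation}
Parametrise this circle by the first measure, and average over all arcs of length
$b$. We find an arc $J$ for which $B=I\times J$ satisfies
\[
\nu_i(B)=b,\qquad\nu_i^-(B)\le2b .
\]
By Lemma \ref{kac} the mean value of $\tau_\rho$ on $B$ is $V_i(\rho)/b$. Apply Lemma
\ref{closing} at a point where $\tau_\rho$ does not exceed its mean. \qed

\pt{3. Proof of Theorem \ref{systole}}.
Put $b=\sqrt{V_i(\rho)/2}$. If $\omega_i(a)\ge b$, Proposition \ref{cross} gives a
geodesic crossing $\zeta$ of $\alpha_i$-length at most $4b=\sqrt{8V_i(\rho)}$.
Otherwise, since the left hand side of (\ref{mass}) is non-negative,
\[
\alpha_i(\lambda_\rho(\zeta))\le\alpha_i(a)\le2\omega_i(a)<2b .
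\]
This proves a). It follows that $\sys_i(\rho)^2\le8V_i(\rho)$, and Theorem \ref{GB}
gives b). \qed

\section{Simple geodesics}

\pt{1. Uniform convergence of lengths}.

\begin{lemma}\label{unif}
Let $\rho_t\in\LL$ and write $l_t(\gamma)=t^{-1}\omega_i(\lambda_{\rho_t}(\gamma))$.
Suppose that $l_t(\gamma)\to l_\infty(\gamma)$ as $t\to\infty$, for every $\gamma$. Then
\[
\sup_{\gamma\ne1}\ \frac{|l_t(\gamma)-l_\infty(\gamma)|}{\ell(\gamma)}\longrightarrow0 .
\]
\end{lemma}

{\bf Proof}. Every geodesic crosses the axis of some element of $\Gamma$. So a compact
box is covered by finitely many boxes of the form (\ref{period}), and its
$\nu_i^{\rho_t}$-mass is $O(t)$.

For a compact box $B=I\times J$, let $\Sigma_B$ be the semigroup of those $\gamma$
for which $\gamma J\subset{\rm int}\,J$ and $\gamma^{-1}I\subset{\rm int}\,I$. Fix
$(x,y)\in B$ and put
\[
L(\gamma)=\log\left|\frac{\varphi_i(x)(\rho_t(\gamma)v_i(y))}{\varphi_i(x)(v_i(y))}\right|.
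\]
For $\gamma,\delta\in\Sigma_B$, formula (\ref{box}) shows that
$|L(\gamma\delta)-L(\gamma)-L(\delta)|$ is the mass of the sub-box of $B$ with
vertices $x,\gamma^{-1}x$ and $y,\delta y$. Also
$L(\gamma^n)/n\to\omega_i(\lambda_{\rho_t}(\gamma))$. Hence
$|L-t\,l_t|\le\nu_i^{\rho_t}(B)$ on $\Sigma_B$, and
\begin{equation}\label{quasi}
|l_t(\gamma\delta)-l_t(\gamma)-l_t(\delta)|\le C_B\qquad(\gamma,\delta\in\Sigma_B)
\end{equation}
for all large $t$, including $t=\infty$.

Choose compact sets $K_1,\dots,K_m\subset\widetilde M$ of diameter at most $1$ whose
images cover $M$, such that the geodesics through $K_k$ lie in the interior of a
compact box $B_k$. By the contraction of visual diameters in the hyperbolic plane,
there is $N_0\ge 2$ with the following property. If an orbit goes from $K_k$ to
$\delta K_k$ in time $s\ge N_0$, then $\delta\in\Sigma_{B_k}$ and $\ell(\delta)\le s+1$.

Let $N\ge N_0$ and $\ell(\gamma)>(m+1)N$. Among the points at times $0,N,\dots,mN$ on
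the axis of $\gamma$, two lie in translates of the same $K_k$. Cutting at these two
points, we write a conjugate of $\gamma$ as $\gamma_1\gamma_2$, where
\[
\gamma_1,\gamma_2\in\Sigma_{B_k},\qquad\ell(\gamma_1)\le(m+1)N,\qquad
\ell(\gamma_2)\le\ell(\gamma)-N/2 .
\]
Let $\varepsilon_t$ be the maximum of $|l_t-l_\infty|$ on the finitely many classes of
length at most $(m+1)N$. Induction and (\ref{quasi}) give
\[
|l_t(\gamma)-l_\infty(\gamma)|\le\varepsilon_t+\frac{2\ell(\gamma)}{N}\,(\varepsilon_t+C),
\]
with $C$ independent of $N$ and $t$. Let $t\to\infty$, and then $N\to\infty$. \qed

\pt{2. Proof of Theorem \ref{simple}}.
Choose a complex structure on $S$ and a holomorphic cubic differential $q\ne0$. It
defines a flat metric with cone points. Every free homotopy class contains a flat
geodesic made of saddle connections. For an oriented saddle connection $e$, let
$m_1(e)\ge m_2(e)\ge m_3(e)$ be the real parts of the integrals over $e$ of the three
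cube roots of $q$. Their sum is zero.

Here, and only here, we use the following theorem of Loftin--Tamburelli--Wolf
\cite{LTW} and Reid \cite{R}. {\it With a suitable normalisation, the Hitchin
representations $\rho_t$ to $PGL_3(\R)$ associated with the cubic differentials $t^3q$
satisfy, for every $\gamma\ne1$,
\[
\lim_{t\to\infty}t^{-1}\omega_1(\lambda_{\rho_t}(\gamma))=\sum_em_1(e),
\]
where $e$ runs through the saddle connections of a flat geodesic representing $\gamma$.}

Since $\alpha_1(\lambda(\gamma))=2\omega_1(\lambda(\gamma))-\omega_1(\lambda(\gamma^{-1}))$,
it follows that
\begin{equation}\label{lim}
\lim_{t\to\infty}t^{-1}\alpha_1(\lambda_{\rho_t}(\gamma))=\sum_e\big(m_1(e)-m_2(e)\big).
\end{equation}
The term $m_1(e)-m_2(e)$ is the length of $e$ times a continuous function of its
direction $v$. It vanishes exactly when $q(v,v,v)<0$. Call such directions
{\it singular}. There are three at each regular point.

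Take $q$ with a simple zero. The triple cover $\widehat S$ on which $q$ has a cube
root is then a connected translation surface, and the singular directions lift to a
single direction on it. Multiplying $q$ by a generic unit complex number, we may
assume that there is no saddle connection in this direction. Then every outgoing
separatrix is dense in $\widehat S$ \cite{MT}. Its projection to $S$ passes close to a
given regular point in all three singular directions. So the projection crosses
itself transversally.

We claim that the directions of saddle connections without transverse self-crossings
stay away from the singular ones. Suppose not, and take a sequence of such
connections whose directions tend to a singular direction. There are finitely many
saddle connections of bounded length, and none is singular. So their lengths tend to
infinity, and a subsequence converges to an outgoing singular separatrix. A
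transverse self-crossing persists under small perturbations, which is a contradiction.

The flat geodesic of a simple closed curve has no transverse self-crossings. The flat
and hyperbolic lengths of closed curves are comparable. So there is $\kappa>0$ such
that the right hand side of (\ref{lim}) is at least $2\kappa\,\ell(\gamma)$ for all
simple $\gamma$. By Lemma \ref{unif}, for all large $t$,
\[
\alpha_1(\lambda_{\rho_t}(\gamma))\ge\kappa\,t\,\ell(\gamma)\qquad\text{for every simple }\gamma .
\]
The same bound holds for $\alpha_2$, since
$\alpha_2(\lambda(\gamma))=\alpha_1(\lambda(\gamma^{-1}))$. As $\ell$ is bounded below
on $\Gamma-\{1\}$, the theorem follows. \qed

\end{document}
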